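\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{Defi}{Definition}
\newtheorem{example}[prop]{Example}

\DeclareMathOperator{\diam}{diam}
\newcommand{\Dt}{D^{\times}}
\newcommand{\sminus}{\smallsetminus}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\calf}{\mathcal{F}}
\newcommand{\frakm}{\mathfrak{m}}
\newcommand{\frakJ}{\mathfrak{J}}
\newcommand{\qq}{\mathbb{Q}}
\numberwithin{equation}{section}

\begin{document}

\title{Valuations from graphs of diameter three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D$ be any infinite division ring and let $N$ be a normal subgroup of finite index in $\Dt$. We prove that if $\Dt/N$ supports a V-graph of diameter at least $3$, then $N$ is open with respect to at most $\log_4[\Dt:N]$ independent valuations of $D$. Both bounds are sharp. This answers questions of Rapinchuk--Segev--Seitz and of Efrat--Rapinchuk--Segev, and it does so without their finiteness assumptions on $D$. We deduce that every non-abelian finite simple quotient of $\Dt$ factors through the value group of a valuation, and that all finite quotients of $\Dt$ are solvable when $D$ is algebraic over its center.
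\end{abstract}

\maketitle

\section{Introduction}

Let $D$ be a division ring. By a \emph{valuation} of $D$ we mean a homomorphism $v$ from $\Dt$ onto a totally ordered group, possibly non-abelian, which satisfies the ultrametric inequality. Valuations correspond to \emph{valuation rings}: subrings $\calo$ that are stable under conjugation by $\Dt$ and contain $d$ or $d^{-1}$ for each $d\in\Dt$. We write $\calo_v$ and $\frakm_v$ for the ring of $v$ and its maximal ideal. If $v$ is non-trivial, the sets $c\calo_v$, $c\in\Dt$, form a base at $0$ for the \emph{$v$-adic topology}. For a finite set $T$ of valuations, the \emph{$T$-adic topology} is the one generated by the $v$-adic topologies with $v\in T$. Finitely many topologies on $D$, or the valuations defining them, are called \emph{independent} if any choice of one non-empty open set from each topology has non-empty intersection.

The work of Segev \cite{Seg2}, Rapinchuk and Segev \cite{RS}, Rapinchuk, Segev and Seitz \cite{RSS} and Efrat \cite{Efr} showed that a finite index normal subgroup $N$ of $\Dt$ tends to be open for some valuation when a certain graph on $\Dt/N$ has large diameter. Efrat, Rapinchuk and Segev \cite{ERS} put these results in a common framework, and asked whether diameter $3$ is enough if finitely many valuations are allowed. We show that it is, for every division ring.

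\subsection{V-graphs of diameter at least three}
Let $D$ be infinite, let $N$ be a normal subgroup of finite index in $\Dt$, and write $a^*=aN$.

\begin{Defi}[\cite{ERS}]
A \emph{V-graph} supported by $\Dt/N$ is an undirected graph on the non-identity elements of $\Dt/N$ whose distance function $d$ satisfies, for $a,b,c\in\Dt\sminus N$:
\begin{itemize}
\item[(V1)] $a-b\in N$ implies $d(a^*,b^*)\le1$;
\item[(V2)] $d(a^*,b^*)\le 1$ implies $d((a^{-1})^*,b^*)\le1$;
\item[(V3)] $ab\notin N$, $d(a^*,c^*)\le1$ and $d(a^*b^*,c^*)\le1$ imply $d(b^*,c^*)\le1$.
\end{itemize}
\end{Defi}

The basic examples are the commuting graph of $\Dt/N$ and the Milnor $K$-graph of a field modulo $N$; see \cite[\S1.3]{ERS}. A disconnected graph has diameter $\infty$.

\begin{thmA}
Let $D$ be an infinite division ring and let $N$ be a normal subgroup of finite index in $\Dt$. Suppose that $\Dt/N$ supports a V-graph $\Delta$ with $\diam(\Delta)\ge3$. Then there are independent non-trivial valuations $v_1,\dots,v_r$ of $D$, with $r\ge1$, and proper normal subgroups $N_1,\dots,N_r$ of $\Dt$, with $N_i$ open in the $v_i$-adic topology, such that:
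\begin{enumerate}
\item $N=N_1\cap\dots\cap N_r$ and $\Dt/N\cong\prod_i\Dt/N_i$; in particular $N$ is open in the $\{v_1,\dots,v_r\}$-adic topology;
\item $4^r\le[\Dt:N]$;
\item $r=1$ if $\diam(\Delta)\ge4$;
\item if $D$ is finite-dimensional over its center, and the center has finite transcendence degree over its prime field, then all $v_i$ have height one.
\end{enumerate}
\end{thmA}

Theorem A gives positive answers to \cite[Question 2]{ERS} and to \cite[Question 1]{RSS}. These questions concern fields and finite-dimensional algebras over finitely generated fields. The conclusion fails for diameter $2$, by \cite[\S5]{R} and \cite[Example 11.3]{ERS}. The bound in (2) is attained for every $r$ (Example \ref{ex sharp}).

\subsection{Separated pairs}
Very little of the graph is needed. Suppose that $-1\in N$. For $x\in\Dt\sminus N$ let $A_x$ be the subgroup of $\Dt$ generated by the set of sums $N+xN$.

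\begin{Defi}
A pair $x,y\in\Dt\sminus N$ is \emph{separated} for $N$ if $A_x\cap A_y=N$.
\end{Defi}

Vertices at distance at least $3$ in a V-graph give a separated pair (Lemma \ref{lem graph}). So do two \emph{rigid} elements, that is, elements $z$ with $N+zN\subseteq N\cup zN$ (cf.\ \cite{AEJ}), whose images generate cyclic subgroups of $\Dt/N$ with trivial intersection.

\begin{thmB}
Let $D$ be an infinite division ring, let $N$ be a normal subgroup of finite index in $\Dt$ containing $-1$, and let $x,y$ be separated for $N$. Then there are independent non-trivial valuations $v_1,\dots,v_r$ of $D$, and $v_i$-adically open normal subgroups $N_i$ of $\Dt$, such that $N=\bigcap_iN_i$ and $x,y$ are separated for each $N_i$. The $\{v_1,\dots,v_r\}$-adic topology is the coarsest ring topology on $D$ in which $N$ is open.
\end{thmB}

The proof has three steps.

\medskip\noindent
{\bf Step 1} (\S\ref{sect top}). The sets $c(N-1)$ generate a ring topology $\tau_N$. It has a bounded open subring that is stable under conjugation, and the set $(1+xN)^{-1}$ is bounded.

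\medskip\noindent
{\bf Step 2} (\S\ref{sect notV}). If $\tau_N$ is not of type V, then the pigeonhole principle, applied to the cosets $(1+a)N$ with $a\in xN$, produces a central idempotent in the completion of $D$. This idempotent splits $\Dt/N$ into two factors to which induction applies.

\medskip\noindent
{\bf Step 3} (\S\ref{sect V}). If $\tau_N$ is of type V, then it comes from a valuation. For fields this would follow from the classical description of V-topologies (see \cite{PZ}). For division rings we have to exclude behavior like that of the non-invariant chain orders of Brungs and Dubrovin \cite{BD}, and the separated pair is used a second time.

\subsection{Finite quotients of $\Dt$}
Every finite group is a quotient of $\Dt$ for a suitable $D$, because free groups occur as value groups (Example \ref{ex MN}). For simple groups, value groups turn out to be the only source.

\begin{thmC}
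Let $D$ be a division ring.
\begin{enumerate}
\item Every homomorphism from $\Dt$ onto a non-abelian finite simple group factors through a valuation of $D$.
\item If $D$ is algebraic over its center, then every finite quotient of $\Dt$ is solvable.
\end{enumerate}
\end{thmC}

Theorem C uses a result of Segev \cite{Seg1} which depends on the classification of finite simple groups. Theorems A and B do not use the classification.

\subsection{Earlier work}
For diameter at least $4$, openness with respect to one valuation was proved in \cite{RS} for commuting graphs and in \cite{Efr} for Milnor $K$-graphs. For all V-graphs it is \cite[Theorem A]{ERS}, where $D$ is a field or a finite-dimensional algebra over a field of finite transcendence degree. Theorem A(3) removes this restriction on $D$.

For diameter $3$, Rapinchuk \cite{R} treated commuting graphs of division algebras over global fields. The other results known to us assume $D$ finite-dimensional and need a further hypothesis. This is either property $(3\frac12)$, in \cite{RSS} and \cite[Theorem 7.5]{ERS}, or the total ordering of an auxiliary group, in \cite[Theorem C]{ERS}.

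For $D$ finite-dimensional over its center, the non-existence of non-abelian finite simple quotients is due to Segev and Seitz \cite{Seg2,SS}, and Theorem C(2) is the main theorem of \cite{RSS}. The locally finite-dimensional case follows from that theorem at once. Algebraic division rings which are not locally finite-dimensional have recently been announced in \cite{O}. It was pointed out in \cite{ERS} that a diameter $3$ theorem would allow one to replace the verification of property $(3\frac12)$ in \cite{RSS} by \cite{Seg1}, and \S\ref{sect quot} follows that suggestion.

Several ingredients of our proof have earlier sources. Lemmas \ref{lem additive} and \ref{lem U} adapt computations from \cite{Seg2,RS,RSS}, in the form given in \cite[\S4]{ERS}. For fields, the topology generated by a multiplicative subgroup appears in the theory of definable valuations; see \cite{DHK}. Decompositions of field topologies into V-topologies are studied in \cite{PZ} and by Johnson \cite{J}, although we use no results from these papers. Lemma \ref{lem Dietzmann} is Dietzmann's argument from group theory, and Lemma \ref{lem divisors} is a version of the Artin--Asano theory of divisors.

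\section{Neighborhoods and bounded sets}\label{sect prelim}

Until the end of \S\ref{sect proofs}, $D$ is an infinite division ring and $N$ is a normal subgroup of finite index in $\Dt$. We put
\[
G=\Dt/N,\qquad m=|G|,\qquad S=N-1=\{s\in D\mid 1+s\in N\},
\]
and regard elements of $G$ as subsets of $D$. A subset of $D$ is \emph{invariant} (resp.\ \emph{$N$-invariant}) if it is stable under conjugation by $\Dt$ (resp.\ by $N$). Subrings contain $1$. The product of two subsets of $D$ is the set of products, except that the product of two additive subgroups means the additive span of that set.

The set $S$ is invariant, and $cS=Sc=\{s\mid c+s\in cN\}$ for $c\in\Dt$. Call a subset of $D$ a \emph{neighborhood} if it contains a finite intersection of sets $cS$. Neighborhoods are preserved by finite intersections, and by left and right multiplication by elements of $\Dt$. We use the following theorem of Turnwald.

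\begin{prop}[{\cite[Proposition 1.3]{Tu}; see also \cite[Proposition 3.7]{ERS}}]\label{prop Tu}
For any $x_1,\dots,x_k\in\Dt$ there is $c\in\Dt$ with $1+cx_j\in N$ for all $j$.
\end{prop}

\begin{lemma}\label{lem meets}
Every neighborhood meets every coset of $N$.
\end{lemma}
\begin{proof}
By Proposition \ref{prop Tu}, every neighborhood contains a non-zero element. Let $V$ be a neighborhood, let $t_1,\dots,t_m$ be a transversal for $N$, and take $0\ne c\in\bigcap_iVt_i^{-1}$. The elements $ct_i\in V$ again form a transversal.
\end{proof}

Suppose that $-1\in N$ and $x\in\Dt\sminus N$. Then $N\subseteq A_x$, and $A_x$ is generated by $N$ and $1+xN$. Also $x\in A_x$, since $1+a\in xN$ whenever $a^{-1}\in S\cap x^{-1}N$. Hence if $x,y$ are separated, $G$ has two non-trivial subgroups with trivial intersection, and so
\begin{equation}\label{eq four}
|G|\ge4 .
\end{equation}

\begin{lemma}\label{lem graph}
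If $d(x^*,y^*)\ge3$ in a V-graph supported by $G$, then $-1\in N$ and $x,y$ are separated for $N$.
\end{lemma}
\begin{proof}
Every coset contains an element $a$ with $a-(-1)\in N$, by Lemma \ref{lem meets}. If $-1\notin N$, then (V1) puts $(-1)^*$ within distance $1$ of every vertex, which is impossible. So $-1\in N$.

For $z\in\Dt\sminus N$, axioms (V2) and (V3) show that
\[
C(z)=N\cup\{c\in\Dt\sminus N\mid d(c^*,z^*)\le1\}
\]
is a subgroup. It contains $N+zN$ by (V1), so it contains $A_z$. Finally $C(x)\cap C(y)=N$, because $d(x^*,y^*)\ge3$.
\end{proof}

Call $T\subseteq D$ \emph{bounded} if $VT\subseteq S$ for some neighborhood $V$. As $S$ is invariant, this is equivalent to $TV\subseteq S$. If $W\supseteq\bigcap_ic_iS$ is any neighborhood, then $(\bigcap_ic_iV)T\subseteq W$. It follows that finite sets are bounded, and that finite unions and products of bounded sets are bounded. The set $D$ is not bounded, since $-1\notin S$.

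\section{The topology $\tau_N$}\label{sect top}

In \S\S\ref{sect top}--\ref{sect V} we assume that $-1\in N$, and we fix a separated pair $x,y$. Put
\[
A=A_x,\qquad B=A_y,\qquad P=S\cap xN,\qquad Q=S\cap yN .
\]
The sets $P$ and $Q$ are non-empty and $N$-invariant. We shall repeatedly use the relations
\begin{equation}\label{eq basic}
N+xN\subseteq A,\qquad N+yN\subseteq B,\qquad A\cap B=N .
\end{equation}
Everything proved for $x$ also holds for $y$, and conversely.

\begin{lemma}\label{lem additive}
Some additive subgroup of $D$ contained in $S$ is a neighborhood. Consequently the additive span of a bounded set is bounded.
\end{lemma}
\begin{proof}
Fix $a\in P$ and $b\in Q$, and let $W=\{t\in D\mid t+a\in N,\ t+b\in N\}$. Then $1\in W$. For $t\in W$, \eqref{eq basic} gives $t\in N$ and $t+a+b\in N$.

Let $V=aS\cap(-aS)\cap bS\cap(-bS)$. For $j\in V$ we have $a\pm j\in xN$ and $b\pm j\in yN$. So for $t\in W$,
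\[
t+j+a=t+(a+j)=(t+a+b)-(b-j)\in A\cap B=N .
\]
Symmetrically $t+j+b\in N$. Thus $W+V\subseteq W$. Since $V=-V$, the additive span $S_0$ of $V$ satisfies $1+S_0\subseteq W\subseteq N$.

If $T$ is bounded, then $V'T\subseteq S_0$ for some neighborhood $V'$, and the same inclusion holds for the span of $T$.
\end{proof}

\begin{lemma}\label{lem T}
The set $T_x=\{(1+a)^{-1}\mid a\in xN\}$ is bounded.
\end{lemma}
\begin{proof}
Choose a transversal $s_1,\dots,s_m$ for $N$ inside $S$, and put $V=S\cap\bigcap_i(-s_iS)$. Let $j\in V$, $a\in xN$ and $\alpha=1+a$. We show that $1+j\alpha^{-1}\in N$.

For every $s\in S$ we have
\[
1+s\alpha^{-1}=((1+s)+a)\alpha^{-1}\in A .
\]
This applies to $j$. It also applies to the element $s=s_i$ for which $s\alpha^{-1}\in yN$, and for this element it gives $1+s\alpha^{-1}\in A\cap B=N$. Since $j-s\in sN$,
\[
1+j\alpha^{-1}=(1+s\alpha^{-1})+(j-s)\alpha^{-1}\in N+yN\subseteq B .
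\]
Hence $1+j\alpha^{-1}\in A\cap B=N$.
\end{proof}

\begin{lemma}\label{lem U}
The group $U_y=\{n\in N\mid nQ=Q\}$ is bounded and $N$-invariant. It contains $1+P$, and $U_y-1$ is a neighborhood.
\end{lemma}
\begin{proof}
The identity $(1+a)^{-1}=1-a(1+a)^{-1}$ shows that $1+P$ and $1+Q$ are closed under inversion. In particular $1+Q\subseteq T_y$, so $Q$ is bounded. Hence so is $U_y$, which lies in $Qb^{-1}$ for any $b\in Q$. It is $N$-invariant because $Q$ is.

For $a\in P$ and $b\in Q$ we have $1+a+b\in N$ by \eqref{eq basic}, so $(1+a)^{-1}b\in Q$. As $1+P$ is closed under inversion, $1+P\subseteq U_y$.

Fix $a\in P$ and let $j\in S\cap aS\cap(1+a)S$. Then $a+j\in P$ and $(1+j)^{-1}a\in P$. Therefore
\[
1+j=(1+a+j)\bigl(1+(1+j)^{-1}a\bigr)^{-1}\in U_y .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem Dietzmann}
Let $M_1,\dots,M_k$ be bounded, $N$-invariant, multiplicatively closed sets. Then their conjugates generate a bounded invariant subring of $D$.
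\end{lemma}
\begin{proof}
Each $M_i$ has finitely many conjugates, so we may assume that the list is closed under conjugation. Then $M=\bigcup_iM_i$ is bounded and invariant. In a product of more than $k$ non-zero elements of $M$, two factors $u,u'$ lie in the same $M_i$. The identity
\[
u\,w_1\cdots w_l\,u'=(uu')(u'^{-1}w_1u')\cdots(u'^{-1}w_lu')
\]
then shortens the product. So the monoid generated by $M$ lies in the bounded set $\{1\}\cup M\cup\dots\cup M^k$. Now apply Lemma \ref{lem additive}.
\end{proof}

Let $R_0$ be the subring generated by all conjugates of the groups $U_z$, where $z$ runs over the members of all separated pairs for $N$. There are only finitely many such groups, so $R_0$ is bounded and invariant. It is also a neighborhood, and it is preserved by every automorphism of $D$ that preserves $N$. Call a subring \emph{admissible} if it is bounded, invariant and contains $R_0$.

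If $R$ is admissible, then $cR=Rc$ for all $c\in D$, so left and right $R$-submodules of $D$ are the same. By Lemma \ref{lem U}, $R$ contains $P$ and $Q$.

\begin{prop}\label{prop top}
The neighborhoods are the neighborhoods of $0$ in a non-discrete Hausdorff ring topology $\tau_N$ on $D$. This is the coarsest ring topology in which $N$ is open. If $R$ is admissible, then:
\begin{enumerate}
\item the sets $cR$, $c\in\Dt$, form a base at $0$, and a set is bounded if and only if it lies in one of them;
\item every element of $D$ is a quotient of two elements of $R$;
\item the Jacobson radical of $R$ is open.
\end{enumerate}
\end{prop}
\begin{proof}
Each $cR$ is a bounded neighborhood. Since $R$ is bounded, each neighborhood contains some $cR$. Since $R$ is a neighborhood, each bounded set lies in some $cR$. The additive groups $cR$ satisfy $(cR)(c'R)=cc'R$, so they define a ring topology. It is non-discrete by Lemma \ref{lem meets}, and Hausdorff because $c\notin-cS$. The subgroup $N=1+S$ is open. In any ring topology in which $N$ is open, all the sets $cS$ are open. This proves the first assertions and (1).

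For (2), write $d=(dc)c^{-1}$ with $0\ne c\in R\cap d^{-1}R$. For (3), choose $c\ne0$ with $1+cR\subseteq U_y\subseteq R^\times$. Then $cR$ lies in the radical.
\end{proof}

For $a\in xN$ put
\[
\theta(a)=(1+a)^{-1},\qquad \eta(a)=a(1+a)^{-1}=1-\theta(a).
\]
The next lemma is the link between the finite group $G$ and the ideal theory of admissible rings. It will be used in both of the following sections.

\begin{lemma}\label{lem key}
Let $E$ be an additive subgroup of $D$ containing $1$ and $T_x$. If $a,a'\in xN$ and $(1+a)N=(1+a')N$, then
\[
1\in\theta(a)E+\eta(a')E .
\]
\end{lemma}
\begin{proof}
Write $\theta,\eta,\theta',\eta'$ for the values at $a$ and $a'$, and put
\[
w=\theta-\eta'=\theta'-\eta .
\]
By hypothesis $\eta'\theta^{-1}$ and $\eta\theta'^{-1}$ lie in $xN$. Hence $w\ne0$, and
\[
\theta w^{-1}=(1-\eta'\theta^{-1})^{-1}\in T_x,\qquad \theta'w^{-1}=(1-\eta\theta'^{-1})^{-1}\in T_x .
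\]
Since $\theta+\theta'=1+w$, we obtain $w^{-1}=\theta w^{-1}+\theta'w^{-1}-1\in E$. Finally $1=\theta w^{-1}-\eta'w^{-1}$.
\end{proof}

We say that $\tau_N$ is \emph{of type V} if there is a bounded set which contains $d$ or $d^{-1}$ for every $d\in\Dt$.

\section{The case where $\tau_N$ is not of type V}\label{sect notV}

Our aim here is the following reduction.

\begin{thm}\label{thm split}
Suppose that $\tau_N$ is not of type V. Then there are independent ring topologies $\tau_1,\tau_2$ on $D$, both coarser than $\tau_N$, and $\tau_i$-open normal subgroups $N_i$ of $\Dt$, such that $N=N_1\cap N_2$ and $x,y$ are separated for $N_1$ and for $N_2$. Moreover $G\cong\Dt/N_1\times\Dt/N_2$, and both factors are non-trivial.
\end{thm}

Throughout the section $\tau_N$ is not of type V, $R=R_0$, and $\frakJ$ is the Jacobson radical of $R$. Let $E$ be the additive span of $1$ and the conjugates of $T_x$. Since $T_x$ is $N$-invariant, it has finitely many conjugates. So $E$ is bounded and invariant, and $dE=Ed$ for all $d\in D$. All the elements $\theta(a)$ and $\eta(a)$ lie in $E$.

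\begin{lemma}\label{lem approx}
For every neighborhood $V$ there is $a\in xN$ with $\theta(a)\eta(a)\in V$ and $\theta(a),\eta(a)\notin\frakJ$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem meets} there is $h\in N\cap R$ with $hRE^4\subseteq V$. Let $T=h^{-2m}R$, and let $c_1,\dots,c_m$ be a transversal for $N$. Choose $d\in\Dt$ such that neither $d$ nor $d^{-1}$ lies in the bounded set $\bigcup_i(Tc_i^{-1}\cup c_iT)$. For a suitable $i$ the element $t=dc_i$ lies in $xN$, and $t,t^{-1}\notin T$.

Put $a_i=th^i\in xN$. Two of the $m+1$ elements $1+a_0,1+a_2,\dots,1+a_{2m}$ lie in the same coset of $N$. Thus there are $0\le i<k<j\le2m$ with $(1+a_i)N=(1+a_j)N$. Let $a=a_k$, $\theta=\theta(a)$ and $\eta=\eta(a)$. Then
\[
\theta\,\eta(a_j)=\eta\,h^{j-k}\,\theta(a_j)\in hRE^2,\qquad
\theta(a_i)\,\eta=\eta(a_i)\,h^{k-i}\,\theta\in hRE^2 .
\]
By Lemma \ref{lem key}, $1\in\eta(a_j)E+E\theta(a_i)$. Multiplying on the left by $\theta$ and on the right by $\eta$, we get $\theta\eta\in hRE^4\subseteq V$.

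If $\eta\in\frakJ$, then $\theta\in R^\times$, so $a=\theta^{-1}-1\in R$ and $t=ah^{-k}\in T$. If $\theta\in\frakJ$, then $\eta\in R^\times$, so $a^{-1}=\eta^{-1}-1\in R$ and $t^{-1}=h^ka^{-1}\in T$. Both conclusions are false.
\end{proof}

Let $\widehat D$ be the completion of $D$ for $\tau_N$. It is a Hausdorff topological ring.

\begin{lemma}\label{lem idem}
The ring $\widehat D$ has a central idempotent $\epsilon\ne0,1$.
\end{lemma}
\begin{proof}
Since $G$ is finite, a single coset occurs as $(1+a)N$ in Lemma \ref{lem approx} for every $V$. So there is a net of elements $a\in xN$ along which $(1+a)N$ is constant, $\theta(a)\eta(a)\to0$, and $\theta(a),\eta(a)\notin\frakJ$.

Let $\theta,\eta$ and $\theta',\eta'$ belong to two terms of this net. Lemma \ref{lem key} gives $1\in\eta E+E\theta'$ and $1\in\theta E+E\eta'$. Inserting these between the factors of $\theta\eta'$ and of $\eta\theta'$, respectively, we find
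\[
\theta-\theta'=\theta\eta'-\eta\theta'\in\theta\eta E^2+\theta'\eta'E^2 .
\]
Hence $\theta(a)$ is a Cauchy net. Its limit $\epsilon$ is idempotent, and $\epsilon\ne0,1$ because $\frakJ$ is open.

For $r\in R$, both $\theta r\eta$ and $\eta r\theta$ lie in $\theta\eta R$. In the limit, $\epsilon r(1-\epsilon)=(1-\epsilon)r\epsilon=0$, so $\epsilon r=r\epsilon$. By Proposition \ref{prop top}(2), $\epsilon$ commutes with $D$, and hence with $\widehat D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm split}]
Put $\epsilon_1=\epsilon$ and $\epsilon_2=1-\epsilon$, so that $\widehat D=\epsilon_1\widehat D\times\epsilon_2\widehat D$ as topological rings. Let $\tau_i$ be the topology induced on $D$ by the embedding $d\mapsto\epsilon_id$, and let $D_i$ denote $D$ with this topology. The diagonal copy of $D$ is dense in $D_1\times D_2$, and it carries the topology $\tau_N$. In particular $\tau_1$ and $\tau_2$ are independent.

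For a subgroup $H$ with $N\subseteq H\subseteq\Dt$, let $H_i$ be its closure in $D_i^\times$, and let $\widetilde H$ be the closure of its diagonal copy in $D_1^\times\times D_2^\times$. These closures are multiplicatively closed and contain all $m$-th powers, so they are subgroups. The subgroup $H_i$ is closed of finite index, hence open. As $H$ is $\tau_N$-closed in $\Dt$, the intersection of $\widetilde H$ with the diagonal is $H$.

We claim that $A=A_1\cap A_2$. Let $u\in D\sminus\{0,1\}$ tend to $(1,0)$ in $D_1\times D_2$. For $n\in N$ and $a\in xN$, the elements $nu^m+x(1-u)^m$ and $1+au^m$ lie in $A$. They tend to $(n,x)$ and $(1+a,1)$, respectively. Therefore $\widetilde A$ contains $(n,x)(1,x)^{-1}=(n,1)$ and $(1+a,1)$. So it contains $A\times1$, and hence $A_1\times1$. By symmetry $\widetilde A=A_1\times A_2$, and the claim follows. In the same way $B=B_1\cap B_2$.

Thus $N=(A_1\cap B_1)\cap(A_2\cap B_2)$, where $A_i\cap B_i$ is $\tau_i$-open and $\tau_i$-closed in $\Dt$. By independence, $N$ is $\tau_i$-dense in $A_i\cap B_i$. Hence the closure $N_i$, which is normal in $\Dt$, equals $A_i\cap B_i$. In particular $N=N_1\cap N_2$.

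Suppose that $x\in N_i$. Then $-1$ is in the $\tau_i$-closure of $xN$, so $\epsilon_i(1+a)\to0$ along a net of elements $a\in xN$. Since $T_x$ is bounded, also $\epsilon_i=\epsilon_i(1+a)\theta(a)\to0$, a contradiction. So $x\notin N_i$, and likewise $y\notin N_i$. By continuity $N_i+xN_i\subseteq A_i$ and $N_i+yN_i\subseteq B_i$. Therefore $x,y$ are separated for $N_i$.

Finally, every coset of $N_1$ meets every coset of $N_2$, by independence. This gives the product decomposition.
\end{proof}

\section{The case where $\tau_N$ is of type V}\label{sect V}

In this section we prove:

\begin{thm}\label{thm V}
Suppose that $\tau_N$ is of type V. Then $\tau_N$ is the topology of a non-trivial valuation of $D$. The valuation can be chosen so that its ring is preserved by every automorphism of $D$ that preserves $N$.
\end{thm}

By Proposition \ref{prop top}, it suffices to find an admissible ring, preserved by these automorphisms, which contains $d$ or $d^{-1}$ for each $d\in\Dt$. We first note that
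\begin{equation}\label{eq V}
\{d\in\Dt\mid d^{-1}\notin V\}\ \text{ is bounded for every neighborhood }V.
\end{equation}
Indeed, suppose that $cR_0$ contains every element of $\Dt$ or its inverse, and that $c'R_0\subseteq V$. If $d^{-1}\notin V$, then $cc'^{-1}d^{-1}\notin cR_0$, so $dc'c^{-1}\in cR_0$.

In particular the invariant set
\[
Z=R_0\cup\{d\in\Dt\mid d^{-1}\notin R_0\}
\]
is bounded. If the subring generated by $Z$ is bounded, it has all the required properties. So for the rest of the section we assume that it is not. By Lemma \ref{lem additive}, $\bigcup_kZ^k$ is then unbounded.

\begin{lemma}\label{lem max}
Every conjugacy class of $\Dt$ is bounded. The union $R$ of all admissible rings is admissible, and it contains every bounded, $N$-invariant, multiplicatively closed set.
\end{lemma}
\begin{proof}
Let $c\in\Dt$. By \eqref{eq V}, some $Z^k$ contains an element $d$ with $d^{-1}\in c^{-1}R_0$. Then $c\in dR_0\subseteq Z^{k+1}$, and $Z^{k+1}$ is bounded and invariant. This proves the first assertion.

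Now choose $c$ with $Z\subseteq cR_0$. Suppose that a multiplicatively closed set $M$ contains an element $d$ with $d^{-1}\in c^{-1}R_0$. Then $Z^k\subseteq d^kR_0\subseteq MR_0$ for all $k$, so $M$ is unbounded. By \eqref{eq V}, all bounded multiplicatively closed sets therefore lie in a single bounded set. So $R$ is bounded, and the remaining assertions follow from Lemma \ref{lem Dietzmann}.
\end{proof}

The ring $R$ is preserved by all automorphisms of $D$ that preserve $N$. We shall show that it is a valuation ring. Let $\frakJ$ now denote its Jacobson radical. Lemma \ref{lem max} and \eqref{eq V} give:
\begin{equation}\label{eq grow}
\begin{gathered}
\text{if $Y\subseteq D$ is $N$-invariant and $Y\not\subseteq R$, then some}\\
\text{non-zero product of elements of $Y$ has its inverse in $\frakJ$.}
\end{gathered}
\end{equation}

Let $\calf$ be the set of non-zero, bounded, $N$-invariant $R$-submodules of $D$. Its members are open, and it is closed under sums, products and intersections of two members. For $I\in\calf$ put
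\[
I^\vee=\{d\in D\mid dI\subseteq R\}=\{d\in D\mid Id\subseteq R\}\in\calf .
\]
The two descriptions agree because $R$ is invariant.

\begin{lemma}\label{lem divisors}
There is a surjection $\nu$ from $\calf$ to a totally ordered group, written additively, such that for $I,J\in\calf$:
\begin{enumerate}
\item $\nu(I)\ge\nu(J)$ if and only if $I^\vee\supseteq J^\vee$;
\item $\nu(IJ)=\nu(I)+\nu(J)$, and $\nu(I)\ge0$ if and only if $I\subseteq R$;
\item $\nu(I+J)=\min(\nu(I),\nu(J))$ and $\nu(I\cap J)=\max(\nu(I),\nu(J))$.
\end{enumerate}
\end{lemma}
\begin{proof}
Identify $I$ and $J$ when $I^\vee=J^\vee$. Let $\nu(I)$ be the class of $I$, and order the classes by (1). For $K\in\calf$,
\[
(KI)^\vee=\{d\mid dK\subseteq I^\vee\},\qquad (IK)^\vee=\{d\mid Kd\subseteq I^\vee\}.
\]
So the classes form a partially ordered monoid with identity $\nu(R)$, and (2) holds.

Taking $K=I^\vee$, we see that $(I^\vee I)^\vee$ and $(II^\vee)^\vee$ are rings containing $R$. They are bounded and $N$-invariant, so they equal $R$ by Lemma \ref{lem max}. Thus the classes form a group, with $\nu(I^\vee)=-\nu(I)$.

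Suppose that neither $I$ nor $I^\vee$ lies in $R$. By \eqref{eq grow} there are $d\in I^k$ and $d'\in(I^\vee)^l$ with inverses in $\frakJ$. Then $d^ld'^k$ lies in $I^{kl}(I^\vee)^{kl}\subseteq R$ and has its inverse in $\frakJ$, which is absurd. So the order is total.

The first formula in (3) now follows from $(I+J)^\vee=I^\vee\cap J^\vee$. For the second, clearly $\nu(I\cap J)\ge\max(\nu(I),\nu(J))$. On the other hand $I(I+J)^\vee J\subseteq I\cap J$, so
\[
\nu(I\cap J)\le\nu(I)-\min(\nu(I),\nu(J))+\nu(J)=\max(\nu(I),\nu(J)).\qedhere
\]
\end{proof}

For $d\in\Dt$, let $I(d)$ be the $R$-module generated by the $N$-conjugates of $d$. It lies in $\calf$ by Lemma \ref{lem max}. Call a coset $g\in G$ \emph{comparable} if $a\in R$ or $a^{-1}\in R$ for every $a\in g$. The next three lemmas show that a comparable coset exists.

\begin{lemma}\label{lem full}
Suppose that no coset is comparable. If $g\in G$, $d\in D$ and $d(R\cap g)\subseteq R$, then $d\in R$.
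\end{lemma}
\begin{proof}
For $g\in G$, let $\Lambda_g$ be the set of values $\nu(I)$, where $I\in\calf$ is generated by a subset of $g$. Then $\Lambda_g+\Lambda_h\subseteq\Lambda_{gh}$, so $G_0=\{g\mid0\in\Lambda_g\}$ is a subgroup of $G$. Each $I\in\calf$ is the sum of the finitely many modules in $\calf$ generated by the sets $I\cap g$. By Lemma \ref{lem divisors}(3), every value of $\nu$ therefore lies in some $\Lambda_g$. It follows that
\begin{equation}\label{eq Lambda}
\Lambda_g\cap\Lambda_h\ne\emptyset\ \Longrightarrow\ g^{-1}h\in G_0 .
\end{equation}
Indeed, if $\lambda\in\Lambda_g\cap\Lambda_h$ and $-\lambda\in\Lambda_k$, then $kg,kh\in G_0$.

Let $g\in G$. Choose $a\in g$ with $a,a^{-1}\notin R$, and put $h=(1+a)N$. We have $R+I(a)=R+I(1+a)$ and $\nu(I(a))<0$. Hence $\nu(I(1+a))=\nu(I(a))$, and \eqref{eq Lambda} gives $g^{-1}h\in G_0$. The same argument applies to $a^{-1}\in g^{-1}$, for which $1+a^{-1}\in g^{-1}h$, and it gives $h\in G_0$. So $g\in G_0$.

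Thus some $I\in\calf$ generated by a subset of $g$ has $\nu(I)=0$. That subset lies in $R\cap g$, and $I^\vee=R$. The lemma follows.
\end{proof}

\begin{lemma}\label{lem tame}
Suppose that no coset is comparable. Then $T_x\subseteq R$ or $T_y\subseteq R$.
\end{lemma}
\begin{proof}
Put $L_A=\{j\in D\mid1+jR\subseteq A\}$, and define $L_B$ similarly. We first show that $L_A\in\calf$. It is an $N$-invariant neighborhood, stable under multiplication by $R$.

Let $0\ne j\in L_A$. For $r\in R\cap j^{-1}yN$ we have $1+jr\in A\cap B=N$, so $jr\in Q\subseteq R$. By Lemma \ref{lem full}, $j\in R$. Thus $L_A\subseteq R$. Next, for $j\in L_A$ and $r\in R$,
\[
1+(1+j)^{-1}jr=(1+j)^{-1}(1+j(1+r))\in A .
\]
So $(1+j)^{-1}j\in L_A\subseteq R$, and therefore $1+j\in R^\times$. Finally, for $j,j'\in L_A$ and $r\in R$,
\[
1+(j+j')r=(1+jr)\bigl(1+(1+jr)^{-1}j'r\bigr)\in A,
\]
because $(1+jr)^{-1}j'r\in Rj'R=j'R$. Hence $L_A\in\calf$, and likewise $L_B\in\calf$.

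Let $L=L_A\cap L_B$, so that $1+L\subseteq N$. By Lemma \ref{lem divisors}(3) and symmetry, we may assume that $\nu(L)=\nu(L_A)$. Let $X\in\calf$ be generated by $T_x$. For $a\in xN$ and $l\in L$,
\[
1+\theta(a)l=\theta(a)((1+l)+a)\in A .
\]
Since $L$ is an $R$-module, this shows that $XL\subseteq L_A$. Hence $\nu(X)+\nu(L)\ge\nu(L_A)=\nu(L)$. So $\nu(X)\ge0$, that is, $T_x\subseteq R$.
\end{proof}

\begin{lemma}\label{lem comparable}
Some coset of $N$ is comparable.
\end{lemma}
\begin{proof}
Suppose not. By Lemma \ref{lem tame} we may assume that $T_x\subseteq R$. Choose $a\in xN$ with $a,a^{-1}\notin R$. Then $\theta(a)$ and $\eta(a)$ are non-units of $R$.

Let $\mathfrak M$ be a maximal ideal of $R$ containing $\eta(a)$. All one-sided ideals of $R$ are two-sided, so $R/\mathfrak M$ is a division ring. By \eqref{eq grow}, applied to the $N$-conjugates of $\theta(a)^{-1}$, some product of $N$-conjugates of $\theta(a)$ lies in $\frakJ\subseteq\mathfrak M$. Hence $\theta(a')\in\mathfrak M$ for some $a'=nan^{-1}$ with $n\in N$.

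But $(1+a')N=(1+a)N$. Lemma \ref{lem key}, with $E=R$, gives $1\in\theta(a')R+\eta(a)R\subseteq\mathfrak M$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm V}]
Let $g$ be a comparable coset. The set of $n\in N$ with $n(R\cap g)\subseteq R\cap g$ is bounded, $N$-invariant and multiplicatively closed, so it lies in $R$. Hence for $n\in N\sminus R$ there is $a\in R\cap g$ with $na\notin R$. Since $na\in g$, we get $n^{-1}=a(na)^{-1}\in R$. Thus the coset $N$ is comparable.

Now let $d\in\Dt$. Replacing $d$ by $d^{-1}$ if necessary, we may assume that $d^m\in R$. Let $d_1,\dots,d_k$ be $N$-conjugates of $d$. They all lie in $dN$, so the modules $d_iR$ form a chain. If $d_jR$ is the largest, then, since $d_j^m\in R$,
\[
d_1\cdots d_k\in d_j^kR\subseteq R+I(d)+\dots+I(d)^{m-1}.
\]
So the $N$-conjugates of $d$ generate a bounded monoid, and $d\in R$ by Lemma \ref{lem max}. Therefore $R$ is a valuation ring.
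\end{proof}

\section{Openness with respect to finitely many valuations}\label{sect proofs}

\begin{proof}[Proof of Theorem B]
We use induction on $[\Dt:N]$. If $\tau_N$ is of type V, then Theorem \ref{thm V} gives the result with $r=1$.

Otherwise let $\tau_i$ and $N_i$, $i=1,2$, be as in Theorem \ref{thm split}. Both subgroups have smaller index than $N$, so the theorem holds for each of them. The valuations obtained for $N_i$ generate $\tau_{N_i}$, which is coarser than $\tau_i$. As $\tau_1$ and $\tau_2$ are independent, the union of the two families of valuations is independent. The corresponding subgroups have intersection $N_1\cap N_2=N$. The topology generated by all these valuations is coarser than $\tau_N$, and $N$ is open in it. So it equals $\tau_N$.
\end{proof}

We recall a standard fact.

\begin{lemma}\label{lem abelian}
Let $v$ be a valuation of a division ring $D$ which is algebraic over its center $F$. Then $v(\Dt)$ is abelian and is torsion modulo $v(F^\times)$. The residue division ring is algebraic over its center.
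\end{lemma}
\begin{proof}
In a non-trivial polynomial relation for $d\in\Dt$ over $F$, two non-zero terms have the same value. So $kv(d)\in v(F^\times)$ for some $k\ge1$, and $kv(d)$ is central. In a totally ordered group, $\gamma+\delta<\delta+\gamma$ implies $k\gamma+\delta<\delta+k\gamma$, and similarly for the reverse inequality. Hence $v(d)$ is central.

For $d\in\calo_v$, divide such a relation by a coefficient of least value and reduce it modulo $\frakm_v$. This proves the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem A]
By Lemma \ref{lem graph}, Theorem B applies. Independence shows that the injection $\Dt/N\to\prod_i\Dt/N_i$ is onto. Each factor has order at least $4$, by \eqref{eq four}. This proves (1) and (2).

In the situation of (4), the restriction of $v_i$ to the center has finite height \cite[Ch.~6, \S10]{Bo}. By Lemma \ref{lem abelian}, so does $v_i$. We replace $v_i$ by its coarsening of height one, which defines the same topology.

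For (3), suppose that $r\ge2$. Put $N'=N_1$ and $N''=N_2\cap\dots\cap N_r$. Then $G=G'\times G''$, where $G'=N''/N$ and $G''=N'/N$. Let $g'\in G'$ and $g''\in G''$ be non-trivial. The sets
\[
\{t\in g'N'\mid1-t\in N'\},\qquad\{t\in N''\mid1-t\in g''N''\}
\]
are non-empty, by Lemma \ref{lem meets} for $N'$ and $N''$. They are open in the $v_1$-adic and the $\{v_2,\dots,v_r\}$-adic topology, respectively, so they have a common element $t$. Then $t\in g'$ and $t-1\in g''$, and (V1) shows that $g'$ and $g''$ are adjacent.

As the sets $C(z)$ in the proof of Lemma \ref{lem graph} are subgroups, it follows that every vertex is within distance $1$ of each of its non-trivial components in $G'\times G''$. Now take two vertices. If they lie in the same factor, their distance is at most $2$. Otherwise one of them has a non-trivial component in $G'$ and the other has a non-trivial component in $G''$, so their distance is at most $3$. Thus $\diam(\Delta)\le3$.
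\end{proof}

\section{Non-solvable quotients}\label{sect quot}

A finite group is \emph{minimal non-solvable} if it is not solvable but all its proper quotients are. Such a group is directly indecomposable and has no non-trivial abelian normal subgroup. Segev \cite{Seg1} proved that its commuting graph has diameter at least $3$.

In this section $D$ is a division ring and $G=\Dt/N$ is minimal non-solvable. By Wedderburn's theorem, $D$ is infinite.

\begin{lemma}\label{lem level0}
There is a valuation ring $\calo\ne D$, with maximal ideal $\frakm$, such that $1+\frakm\subseteq N$ and $\calo$ is preserved by all automorphisms of $D$ that preserve $N$.
\end{lemma}
\begin{proof}
By Segev's theorem and Lemma \ref{lem graph}, $N$ has a separated pair. Since $G$ is indecomposable, Theorem \ref{thm split} shows that $\tau_N$ is of type V. Let $R$ be the valuation ring given by Theorem \ref{thm V}, and put
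\[
L=\{j\in D\mid1+jR\subseteq N\},\qquad\calo=\{d\in D\mid dL\subseteq L\}.
\]
The modules $jR$ form a chain, so $L$ is an $R$-module. It is invariant and non-zero, and $-1\notin L$. Hence $\calo$ is a valuation ring with $R\subseteq\calo\ne D$, and it is preserved by the automorphisms in question. Also $L$ is the largest $\calo$-module contained in $N-1$.

Let $H$ be the image of $1+\frakm$ in $G$, a normal subgroup, and suppose that $H\ne1$. Since $H$ is finite, it is the image of $1+j\calo$ for some $j\in\frakm$. Then $j\notin L$, so $L'=j^{-1}L=Lj^{-1}$ is contained in $\frakm$. As $j^{-1}\notin\calo$, the module $L'$ properly contains $L$. So $1+L'$ has non-trivial image in $H$.

For $s\in j\calo$ and $t\in L'$ we have $st,ts\in L$. Hence
\[
(1+s)(1+t)(1+s)^{-1}(1+t)^{-1}=1+(st-ts)(1+s)^{-1}(1+t)^{-1}\in1+L\subseteq N .
\]
So the center of $H$ is a non-trivial abelian normal subgroup of $G$, a contradiction.
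\end{proof}

\begin{prop}\label{prop quot}
There is a valuation $v$ of $D$ with $1+\frakm_v\subseteq N$ and $\calo_v^\times N\ne\Dt$.
\end{prop}
\begin{proof}
Consider the valuation rings $\calo$ of $D$, including $D$ itself, for which $1+\frakm\subseteq N$. The intersection of a chain of such rings is again one, since its maximal ideal is the union of their maximal ideals. By Zorn's lemma there is a minimal one, $\calo$.

Suppose that $\calo^\times N=\Dt$. Let $\overline D=\calo/\frakm$, and let $\overline N$ be the image of $N\cap\calo^\times$ in $\overline D$. Then $\overline D^\times/\overline N\cong G$. Apply Lemma \ref{lem level0} to $\overline D$ and $\overline N$, and let $\calo'\subsetneq\calo$ be the preimage of the resulting valuation ring.

Conjugation by an element of $\Dt$ induces an automorphism of $\overline D$ which preserves $\overline N$. Therefore $\calo'$ is invariant, and so it is a valuation ring of $D$. Its maximal ideal $\frakm'$ satisfies $1+\frakm'\subseteq N$. This contradicts the minimality of $\calo$.
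\end{proof}

\begin{proof}[Proof of Theorem C]
(1) Let $N$ be the kernel, and take $v$ as in Proposition \ref{prop quot}. Then $\calo_v^\times N/N$ is a proper normal subgroup of a simple group. So $\calo_v^\times\subseteq N$, and the homomorphism factors through $v$.

(2) Among all division rings algebraic over their centers, choose $D$ and a non-solvable finite quotient $G=\Dt/N$ of least possible order. Then $G$ is minimal non-solvable. Take $v$ as in Proposition \ref{prop quot}, and put $G_1=\calo_v^\times N/N$.

The group $G_1$ is smaller than $G$, and it is a quotient of the multiplicative group of the residue division ring. By Lemma \ref{lem abelian} and the choice of $G$, it is solvable. The group $G/G_1$ is a quotient of $v(\Dt)$, so it is abelian by the same lemma. Thus $G$ is solvable, a contradiction.
\end{proof}

\section{Examples}

\begin{example}[The number of valuations]\label{ex sharp}
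This is a variant of \cite[Example 11.7]{ERS}. Let $p_1,\dots,p_r$ be distinct primes congruent to $1$ modulo $4$. Let $N$ consist of the elements of $\qq^\times$ that are squares in every $\qq_{p_i}$. Then $-1\in N$ and $[\qq^\times:N]=4^r$.

Join $a^*$ and $b^*$ when all the Hilbert symbols $(a,b)_{p_i}$ are trivial. The Steinberg relation and bilinearity show that this is a V-graph. Let $x$ be an integer which is a quadratic non-residue modulo every $p_i$, and let $y=p_1\cdots p_r$. Then $x$ and $y$ generate each group $\qq_{p_i}^\times/(\qq_{p_i}^\times)^2$. The Hilbert symbols are non-degenerate, so no vertex is within distance $1$ of both $x^*$ and $y^*$. Thus the diameter is at least $3$.

By weak approximation, a finite set of valuations for which $N$ is open must contain all $r$ of the $p_i$-adic valuations. So the bound in Theorem A(2) is attained for every $r$. Taking $r=2$ shows that diameter $4$ is needed in Theorem A(3).
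\end{example}

\begin{example}[Value groups]\label{ex MN}
Let $G$ be a finite group, and write it as a quotient of a free group $\Gamma$. The group $\Gamma$ can be totally ordered. For any field $k$, the Malcev--Neumann division ring $D=k((\Gamma))$ has a valuation with value group $\Gamma$, so $G$ is a quotient of $\Dt$. Thus every non-abelian finite simple group occurs in Theorem C(1), and Theorem C(2) does not extend to all division rings.
\end{example}

\end{document}
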